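# The Erdős Matching Conjecture holds for all but finitely many matching numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $s_0$ such that the Erdős Matching Conjecture holds for every matching number $s\ge s_0$, every uniformity $k$ and every $n\ge k(s+1)$. The full range of $n$ was previously known only when $s$ is large in terms of $k$. The proof replaces the rounding of fractional matchings by the Ehrhard–Borell inequality, and uses a new inequality for infinitely divisible laws. We also prove an asymptotically sharp rainbow version. It implies that a constant quantile share is universally feasible in fair division.

## 1. Introduction

Let $\nu(\mathcal F)$ be the largest number of pairwise disjoint members of $\mathcal F\subseteq\binom{[n]}k$. Throughout, $q=s+1$. The families
$$\mathcal S=\Big\{A\in\tbinom{[n]}k:A\cap[s]\ne\emptyset\Big\},\qquad \mathcal K=\tbinom{[kq-1]}k$$
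have matching number at most $s$. Erdős [6] conjectured in 1965 that, for $n\ge kq$, one of them is a largest family with this property.

The conjecture also underlies the anti-Ramsey problem for matchings. The formula proposed by Özkahya and Young [21] is stated in terms of this extremal number, and Guo, Lu and Peng [12] rely on the case $k=3$ in their solution for large triple systems.

**Previous results.** The conjecture holds for $k=2$ [7] and $k=3$ [19, 9]. For $k=4$ see [11, 15]. The best results that are uniform in $k$ are due to Frankl [8], for $n\ge(2k-1)s+k$, and to Frankl and Kupavskii [10], for $n\ge(5k-2)s/3$ and $s$ above an absolute constant.

More is known when $s$ is large in terms of $k$. Kolupaev and Kupavskii [18] treated $n<(k+\frac1{100k})(s+1)$, and Cao, Liu and Zhang [4] treated $n\ge(k+0.6)s$. Chi, Sun and Wang recently closed the gap.

**Theorem A** ([5, Theorem 1.4]). *For each $k\ge3$ there is $s_0(k)$ such that the conjecture holds for all $s\ge s_0(k)$ and $n\ge k(s+1)$.*

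For every fixed $s\ge2$, these results leave infinitely many uniformities open. We remove the dependence on $k$.

**Theorem 1.** *There is an absolute constant $s_0$ such that, for all $s\ge s_0$, $k\ge1$ and $n\ge k(s+1)$, every $\mathcal F\subseteq\binom{[n]}k$ with $\nu(\mathcal F)\le s$ satisfies*
$$|\mathcal F|\le\max\left\{\binom nk-\binom{n-s}k,\ \binom{k(s+1)-1}k\right\}.$$

We use Theorem A only for bounded $k$. The proof uses compactness and does not give a numerical value of $s_0$. The finitely many values $2\le s<s_0$ remain open.

Write $\mu(\mathcal F)=|\mathcal F|/\binom nk$ for density. A *rainbow matching* of $\mathcal F_1,\dots,\mathcal F_q$ consists of pairwise disjoint sets $A_i\in\mathcal F_i$. Put
$$\psi(\rho)=\max\{1-e^{-1},\,e^{-\rho}\}.$$
If $k,q\to\infty$ and $(n-kq)/q\to\rho$, then $\mu(\mathcal S)\to1-e^{-1}$ and $\mu(\mathcal K)\to e^{-\rho}$. So the constant in the next theorem is best possible.

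**Theorem 2.** *For all $\rho,\varepsilon>0$ there is $q_0$ such that the following holds. If $k,q\ge q_0$, $n\ge(k+\rho)q$, and $\mathcal F_1,\dots,\mathcal F_q\subseteq\binom{[n]}k$ have density at least $\psi(\rho)+\varepsilon$, then they have a rainbow matching.*

Uniformity in $k$ has a consequence in fair division. Suppose $q$ agents have monotone valuations $v_i$ on the subsets of a finite set of goods. Let $X$ contain each good independently with probability $1/q$. Call a bundle $A$ *$\tau$-acceptable* to agent $i$ if $\mathbb P(v_i(X)\le v_i(A))\ge\tau$.

Babichenko, Feldman, Holzman and Narayan [2] showed that no $\tau>1/e$ can always be guaranteed to all agents. Assuming the rainbow Erdős Matching Conjecture, they obtained $\tau=1/(2e)$. Jain, Mizgerd and Ravichandran [17] improved this to $1/e$ under the same assumption. The following is unconditional.

**Corollary 3.** *For each $\tau<1/e$ and all $q\ge q_0(\tau)$, some allocation gives every agent a $\tau$-acceptable bundle. There is also an absolute $\tau>0$ for which this holds for every $q$.*

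**Outline.** Section 2 proves a sharp tail bound for infinitely divisible laws, with its equality cases. Section 3 reduces the matching problem to this bound. As in [1], the link is linear programming duality, but we cannot round a fractional matching when $k$ is much larger than $s$. We therefore round only at the two ends of the ordered vertex set, and use Gaussian geometry in between. This gives Theorem 2 and a stability statement. Sections 4 and 5 turn stability into the exact result.

## 2. Infinitely divisible laws

Let $\mathcal I(v)$ be the class of infinitely divisible random variables with finite mean whose Lévy measure is supported on $[-v,\infty)$. A Gaussian part is allowed. For such a variable $S$ put
$$d(t)=\mathbb P(S<t),\qquad L(t)=\mathbb E(t-S)_+=\int_{-\infty}^t d(u)\,du.$$
When $d=d(t)>0$, define
$$R=L/d,\qquad y=\log(1/d),\qquad b=R-t+\mathbb ES=\mathbb ES-\mathbb E[S\mid S<t]\ge0.$$

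The use of $R$ and $b$ comes from Ling's proof of Samuels' conjecture, as simplified in [13, 20]. The case $v=0$ of the next lemma is the Poisson limit of the estimate in [20]. The new point is that negative jumps cost only $O(1/R)$.

**Lemma 4.** *Let $C=6/5$. If $S\in\mathcal I(v)$ and $d(t)>0$, then $(R-Cv^2/R)\,y\le b$.*

*Proof.* By scaling, and by letting $v\to0$, it suffices to treat $v=1$. Put $\omega(R)=R-C/R$ and $\Gamma=b-\omega(R)y$. We must show that $\Gamma\ge0$.

Discretizing the Lévy–Khintchine representation expresses $S$ as a weak limit of variables $\mathrm{const}+\sum_{x\in X}xP_x$. Here $X\subset[-1,\infty)$ is a finite set of nonzero rationals, and the $P_x$ are independent Poisson variables with means $\lambda_x$. The approximants can be chosen with mean $\mathbb ES$ and with negative parts bounded in $L^2$. Then $d$ and $L$ converge at continuity points of $d$. Since $\Gamma$ is left-continuous in $t$, it suffices to treat $S=\sum_{x\in X}xP_x$ and rational $t$.

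Suppose $\Gamma<0$ in such a case. Fix $X$. Let $\lambda$ range over a box $[0,\Lambda]^X$ and $t$ over a lattice containing $X$, both chosen to include the counterexample. For small $\varepsilon>0$, the set
$$E=\Big\{(\lambda,t):d>0,\ \Gamma+\varepsilon\sum_x\lambda_x\le-\varepsilon\Big\}$$
is nonempty. On $E$ we have $y>0$ and $\omega(R)>0$, so $R>\sqrt C$.

*The set $E$ is compact.* As $t\to\infty$, $Ry\to0$ uniformly in $\lambda$, so $t$ is bounded above on $E$. It remains to bound $d$ away from zero, which also bounds $t$ below.

Suppose $d\to0$ along a sequence in $E$. Write $S=S'-Z$, separating positive and negative jumps. Since $\mathbb P(S'=0)$ is bounded below, $\mathbb P(Z>-t)\to0$. Hence $t\le0$ eventually. Also $\delta:=\mathbb EZ/(1-t)\to0$: otherwise, along a subsequence, $t$ is bounded and some negative jump has rate bounded below. For $u\ge-t$,
$$(u+1)\mathbb P(Z>u+1)\le\mathbb E[Z;Z>u+1]=\sum_{x<0}|x|\lambda_x\mathbb P(Z+|x|>u+1)\le\mathbb EZ\cdot\mathbb P(Z>u).$$
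Conditioning on $S'$ gives $d(t'-1)\le\delta\, d(t')$ for all $t'\le t$. Thus $R\le1/(1-\delta)\to1$, contradicting $R>\sqrt C$.

*A minimizer.* Take a point minimizing $\Gamma+\varepsilon\sum\lambda_x$. Some $\lambda_x$ is positive, since $\Gamma=0$ when $S=0$. Writing $\partial$ for the derivative in this $\lambda_x$, we have $\partial\Gamma\le-\varepsilon$. We obtain a contradiction by showing $\partial\Gamma\ge0$.

Put
$$u=-x\le1,\qquad z=\frac{d(t+u)}{d(t)},\qquad \ell=\frac{L(t+u)}{d(t)},\qquad c=\frac C{R^2},\qquad\omega=R(1-c).$$
Monotonicity of $d$ gives
$$R+u\le\ell\le R+uz.\tag{1}$$
Since $\partial\,\mathbb Ef(S)=\mathbb E[f(S+x)-f(S)]$, we have $\partial R=\ell-Rz$ and $\partial y=1-z$. Therefore
$$\partial\Gamma=(\ell-Rz)\big(1-(1+c)y\big)-u+\omega(z-1).\tag{2}$$

*Case 1: $u<0$ and $\ell\le Rz$.* Here $z\le1$, and (1) and (2) give $\partial\Gamma\ge(R-\omega)(1-z)\ge0$. This case includes $z=0$.

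In the remaining cases $z>0$. Put $\tau=\log z\le y$ and $\eta=\ell/z-R$. At the threshold $t+u$, the quantities $R,y,b$ become $R+\eta$, $y-\tau$ and $b+\eta-u$. Minimality in $t$ therefore gives
$$\eta-u\ge\eta\Big(1+\frac{cR}{R+\eta}\Big)(y-\tau)-\omega\tau.\tag{3}$$
Set
$$g=\tau-1+e^{-\tau}\ge0,\qquad\theta=z-1+c\Big(z-\frac R{R+\eta}\Big),\qquad Q=\theta(y-\tau)+z(g+c\tau).$$
Substituting $\ell-Rz=z\eta$ and (3) into (2) yields
$$\partial\Gamma\ge\omega(z-1-\tau)-\eta Q.\tag{4}$$
The first term on the right is nonnegative.

*Case 2: $u<0$ and $\eta>0$.* Here $\tau\le0$ and $z(R+\eta)=\ell\le R$, so $\theta\le z-1\le0$. Hence $Q\le(1-z)\tau+zg=\tau+1-z\le0$, and $\partial\Gamma\ge0$.

*Case 3: $u>0$ and $\eta\le0$.* Here $\tau\ge0$ and $\ell\ge R$. So $\theta\ge0$ and $Q\ge0$, and again $\partial\Gamma\ge0$.

*Case 4: $u>0$ and $\eta>0$.* By (1) and then (3),
$$\eta+R(1-e^{-\tau})\le u\le1,\qquad \eta(y-\tau)\le\omega\tau-R(1-e^{-\tau})=R(g-c\tau).\tag{5}$$
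Since $y>0$, this forces $\tau>0$. It also gives $g\ge c\tau$.

With $\xi=1/R$ we have $1-e^{-\tau}<\xi<1$, and so
$$1\le\frac{(1-c)\tau}{1-e^{-\tau}}\le(1-C\xi^2)\frac{-\log(1-\xi)}\xi\le1+\frac\xi2-\frac{13}{15}\xi^2-\frac7{20}\xi^3.$$
The last step drops power series terms with negative coefficients. It follows that $R>2$.

Let $\kappa=c\tau/g\in(0,1]$ and $h=2c(R-1)$. Since $g\le\tau^2/2$, we have $z-1\ge\tau\ge2c/\kappa$. The first part of (5) now gives
$$0<z\eta\le1-(R-1)(z-1)\le1-h/\kappa.$$
In particular $h<\kappa$. Also $z-1+z\eta\le1$, which gives $0\le\theta\le1+c$. By the second part of (5),
$$\frac{\eta Q}g\le(1+c)R(1-\kappa)+(\kappa-h)\Big(1+\frac1\kappa\Big)\le(1-h)\max\Big\{(1+c)R,\ 1+\frac1h\Big\}.$$
Since $h\ge2c$, we have $(1-h)(1+c)R\le\omega$. Since $h\ge C/R\ge1/R$, we have $1/h-h\le\omega$. Thus $\eta Q\le\omega g\le\omega(z-1-\tau)$, and (4) gives $\partial\Gamma\ge0$. ∎

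**Proposition 5.** *Suppose $\mathbb EY\le0$ and $Y$ is not almost surely zero.*

*(a) If $Y\in\mathcal I(0)$, then $\mathbb P(Y\ge0)\le1-1/e$. Equality holds only if $Y$ is distributed as $w(P-1)$, where $w>0$ and $P$ is Poisson with mean $1$.*

*(b) If $Y\in\mathcal I(1)$ and $N$ is an independent Poisson variable with mean $\rho>0$, then $\mathbb P(Y\ge N)<\psi(\rho)$.*

*Proof.* We may assume that $Y$ is nonconstant, so $\mathbb P(Y<0)>0$.

(a) Lemma 4 at $t=0$ gives $Ry\le b\le R$, so $y\le1$. Suppose equality holds. Then $\mathbb EY=0$ and $b-Ry=0$.

Tilt the law of $Y$ by $e^{-\theta Y}$, with $\theta>0$. The tilted law lies in $\mathcal I(0)$ and has finite variance $V$. Let $U=\operatorname{Var}(Y\mid Y<0)$ under this law. Differentiating in $\theta$ gives
$$y'=-b,\qquad R'=U,\qquad b'=U-V.$$
Let $\sigma^2$ and $\Pi$ be the Gaussian variance and Lévy measure of the tilted law. The standard covariance identity, applied to $f(x)=\min(x,0)$, gives
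$$d\,(U+Rb)=\operatorname{Cov}(Y,f(Y))=\sigma^2\mathbb Ef'(Y)+\int x\,\mathbb E[f(Y+x)-f(Y)]\,\Pi(dx)\le d\,V.$$
Hence $(b-Ry)'\le-Uy$. But $b-Ry$ is nonnegative by Lemma 4 and tends to $0$ as $\theta\to0$. Since $y>0$, we get $U=0$.

Thus $Y$ takes a single negative value $-w$, with probability $1/e$. The variable $Y+w$ is nonnegative and infinitely divisible, with an atom of mass $1/e$ at zero. It is therefore compound Poisson with total rate $1$. Its jumps are at least $w$ and its mean is $w$, so all its jumps equal $w$.

(b) The reduction to the crossing point, and the comparison with $\mathbb EY_+$ below, follow [5]. Let $\rho_*=-\log(1-1/e)=0.45867\ldots$. As a function of $\rho$, $\mathbb P(Y\ge N)$ is nonincreasing, while $e^\rho\,\mathbb P(Y\ge N)$ is nondecreasing. So we may assume $\rho=\rho_*$. After adding a constant to $Y$, we may assume $\mathbb EY=0$.

Suppose $\mathbb P(Y<N)\le1/e$. Apply Lemma 4 to $Y-N$ at $t=0$. Here $y\ge1$ and $b=R-\rho$, so $R\le C/\rho$. Consequently
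$$a:=\mathbb EY_+=\mathbb E(-Y)_+\le\mathbb E(N-Y)_+\le C/(e\rho)<0.963.$$

Let $d_j,R_j$ refer to $Y$ at the threshold $j$, and put $f_j=1-d_j$. Our supposition says $\sum_{j\ge0}f_j\rho^j/j!\ge1$. Since $\sum_{j\ge1}f_j\le a$, we obtain
$$d_0\le\rho f_1+\tfrac12\rho^2(a-f_1)\le\rho a.\tag{6}$$
Thus $R_0=a/d_0\ge1/\rho>2.18$. Lemma 4 gives $d_0\ge\varphi(R_0)$, where $\varphi(R)=\exp(-R^2/(R^2-C))$ is increasing. Hence $d_0>0.262$ and $R_0<3.7$.

The function $\varphi(R)(1-\rho^2R/2)$ is log-concave on $[2.18,3.7]$ and exceeds $0.2$ at both endpoints. Substituting $a=R_0d_0$ in (6) therefore gives $(\rho-\rho^2/2)f_1>0.2$. So $d_1<0.44$.

On the other hand, $1\le\mathbb E(1-Y)_+\le a+d_1$, so $2<R_1\le1+a/d_1$. Lemma 4 gives
$$\log\frac1{d_1}\le\frac{R_1(R_1-1)}{R_1^2-C}<1.$$
Therefore $R_1\le1+ea<3.62$. On $[2,3.62]$ the displayed fraction is at most $0.8$. Hence $d_1\ge e^{-0.8}>0.44$, a contradiction. ∎

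## 3. The approximate structure

A family is *shifted* if it is closed under replacing an element of a member by a smaller element outside that member. Families with no rainbow matching can be replaced by shifted families of the same sizes with no rainbow matching [16]. Likewise, a single family can be shifted without increasing $\nu$.

**Lemma 6.** *Let $\mathcal F_1,\dots,\mathcal F_q$ be shifted. If there are $A_i\in\mathcal F_i$ with $\sum_i|A_i\cap[t]|\le t$ for all $t$, then there is a rainbow matching.*

*Proof.* List the elements of all the $A_i$, with multiplicity, in increasing order. The $j$th entry is at least $j$. Replace it by $j$. ∎

We use two known theorems. Let $\gamma$ be standard Gaussian measure and $\Phi$ the standard normal distribution function.

**Ehrhard–Borell inequality** [3]. *If $G,G'$ and $G+G'$ are Borel sets of positive measure, then*
$$\Phi^{-1}(\gamma(G+G'))\ge\Phi^{-1}(\gamma(G))+\Phi^{-1}(\gamma(G')).$$

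For finite unions of polyhedra $G_1,\dots,G_q$ of positive measure, it follows that
$$\sum_i\Phi^{-1}(\gamma(G_i))>0\quad\Longrightarrow\quad0\in G_1+\dots+G_q.\tag{7}$$
Indeed, the measures of $G_1+\dots+G_{q-1}$ and $-G_q$ then sum to more than $1$.

**Sakhanenko's coupling** [22]; see also [23]. *Independent centered variables $\xi_1,\dots,\xi_N$ can be coupled with independent centered Gaussians $\zeta_1,\dots,\zeta_N$ of the same variances so that, for an absolute constant $C_0$ and all $x>0$,*
$$\mathbb P\Big(\max_j\Big|\sum_{i\le j}(\xi_i-\zeta_i)\Big|\ge x\Big)\le C_0x^{-3}\sum_i\mathbb E|\xi_i|^3.$$

From now on, asymptotic statements refer to sequences of instances. No relation between the growth rates of $k$ and $q$ is assumed.

**Proposition 7.** *Let $k,q\to\infty$ and $n=kq+r$, where $r/q\to\rho\in(0,\infty)$. Suppose $\mathcal F_1,\dots,\mathcal F_q\subseteq\binom{[n]}k$ are shifted, have no rainbow matching, and satisfy $\min_i\mu(\mathcal F_i)\ge\psi(\rho)-o(1)$. Then, along a subsequence and for a suitable choice of $i$, either $\mu(\mathcal F_i\setminus\mathcal S)\to0$ or $\mu(\mathcal F_i\setminus\mathcal K)\to0$.*

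*Proof.* Set
$$p=k/n,\quad T=\lfloor\log\min(k,q)\rfloor,\quad M=T^2,\quad h=\lceil q/T\rceil,\quad m=Mh,\quad J=\lfloor r/h\rfloor-2.$$
Then $pm=T+o(1)$ and $J/T\to\rho$.

Divide the first $m$ vertices into $M$ consecutive blocks of size $h$. Do the same for the last $m$ vertices, numbering these blocks from the right. The *type* of a set is the vector $\mathbf x=(x_1,\dots,x_M,x'_1,\dots,x'_M)$ of its intersection sizes with the left and right blocks. Put
$$\ell(\mathbf x)=\sum_jx_j-T+T^{0.45},\qquad\ell'(\mathbf x)=T+T^{0.45}-\sum_jx'_j.$$

Let $I=\{m+1,\dots,n-m\}$. For $g\in\mathbb R^I$ and $m\le t\le n-m$, define
$$W_g(t)=\sqrt{p(1-p)}\Big(\sum_{v\in I,\,v\le t}g_v-\frac tn\sum_{v\in I}g_v\Big).$$
Let $G_i(\mathbf x)$ be the set of $g\in\mathbb R^I$ for which some $A\in\mathcal F_i$ of type $\mathbf x$ satisfies
$$|A\cap[t]|-pt\le\Big(1-\frac tn\Big)\ell(\mathbf x)+\frac tn\ell'(\mathbf x)+W_g(t)\qquad(m\le t\le n-m).\tag{8}$$
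This set is a finite union of polyhedra.

**Step 1: Gaussian approximation.** Let $A$ be a uniform $k$-set, and let $\mathbf X$ be a type with independent Poisson coordinates of mean $1/T$. We claim that, uniformly in $i$ and in the set of types $\mathcal Y$,
$$\mathbb P(A\in\mathcal F_i,\ \operatorname{type}(A)\in\mathcal Y)\le\mathbb E[\gamma(G_i(\mathbf X));\ \mathbf X\in\mathcal Y]+o(1).\tag{9}$$

Let $A_0$ contain each vertex independently with probability $p$, and let $\mathbf x$ be its type. By Poisson approximation, $\mathbf x$ and $\mathbf X$ have total variation distance $o(1)$. With $\xi_v=(\mathbf 1_{v\in A_0}-p)/\sqrt{p(1-p)}$, we have the identity
$$|A_0\cap[t]|-\frac tn|A_0|=\Big(1-\frac tn\Big)\Big(\sum_jx_j-pm\Big)+\frac tn\Big(pm-\sum_jx_j'\Big)+W_\xi(t).\tag{10}$$
Write $\kappa(t)=p\min(t,n-t)$.

Cut the left half of $I$ at the points $2^jm$, and cut the right half symmetrically. Apply Sakhanenko's coupling to the variables $\mathbf 1_{v\in A_0}-p$, independently on each piece. On the $j$th piece from either end, the error exceeds $(2^jT)^{2/5}$ with probability $O((2^jT)^{-1/5})$. These probabilities sum to $o(1)$.

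We obtain a standard Gaussian vector $g\in\mathbb R^I$ independent of $\mathbf x$. With probability $1-o(1)$, the error accumulated between any $t$ and the nearer end of $I$ is $O(\kappa(t)^{2/5})$, and the error over all of $I$ is $O(k^{2/5})$. Since $(\kappa(t)/k)k^{2/5}\le\kappa(t)^{2/5}$, it follows that
$$W_\xi(t)=W_g(t)+O(\kappa(t)^{2/5})\quad\text{for all }t.$$

Now obtain $A$ from $A_0$ by adding or deleting uniformly random vertices until the size is $k$. Given its size, $\Delta=A\triangle A_0$ is uniformly distributed. With probability $1-o(1)$, we have $|\Delta|\le k^{3/5}$ and $\Delta\subseteq I$, so $A$ has type $\mathbf x$.

Condition on a value $|\Delta|\le k^{3/5}$. For $T/2\le j\le k$, the number of elements of $\Delta$ among the first $jq$ vertices is hypergeometric with mean at most $j^{3/5}$. It differs from its mean by more than $j^{2/5}$ with probability at most $2\exp(-j^{1/5}/3)$. The same holds for the last $jq$ vertices. Sum over $j$ and interpolate by monotonicity. With probability $1-o(1)$,
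$$|\Delta\cap[t]|-\frac tn|\Delta|=O(\kappa(t)^{2/5})\qquad(m\le t\le n-m).$$

Thus, with probability $1-o(1)$, the quantity $|A\cap[t]|-pt$ is at most the right side of (10), with $g$ in place of $\xi$, plus $C_1\kappa(t)^{2/5}$. Here $C_1$ is an absolute constant.

We absorb this error by a small translation of $g$. The function $f(t)=C_1(\kappa(t)^{2/5}-\kappa(m)^{2/5})$ vanishes at $m$ and at $n-m$. So $f=W_z$, where $z_v=(f(v)-f(v-1))/\sqrt{p(1-p)}$. By Cauchy–Schwarz,
$$|z|^2=O\Big(\int_{pm}^\infty u^{-6/5}\,du\Big)=o(1).$$
Also $\kappa(m)^{2/5}=o(T^{0.45})$. Hence, with probability $1-o(1)$, inequality (8) holds with $g+z$ in place of $g$. The laws of $g+z$ and $g$ have total variation distance at most $|z|$. This proves (9).

**Step 2: a criterion for a matching.** Call $\mathbf x$ *admissible for $i$* if $x_1=0$, all its coordinates are at most $T$, and $\gamma(G_i(\mathbf x))\ge1/T$. Inadmissible types contribute $o(1)$ to the right side of (9). In particular, every $i$ has an admissible type. For such a type put
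$$u_i(\mathbf x)=\Phi^{-1}\big(\min\{\gamma(G_i(\mathbf x)),\,1-1/T\}\big).$$
Let $P_i(\mathbf x)$ be the vector with coordinates
$$\frac{j-1}T-\sum_{l\le j}x_l\quad(2\le j\le M),\qquad\sum_{l\le j}x'_l-\frac{j-J}T\quad(J<j\le M),\qquad-\ell(\mathbf x),\quad-\ell'(\mathbf x),\quad u_i(\mathbf x).$$

We claim that no choice of admissible types $\mathbf x^1,\dots,\mathbf x^q$ makes all coordinates of $\sum_iP_i(\mathbf x^i)$ positive. Suppose one does. By (7), there are $g^i\in G_i(\mathbf x^i)$ with $\sum_ig^i=0$. Let $A_i\in\mathcal F_i$ be corresponding sets in (8). We check the condition of Lemma 6.

- For $t$ in the $j$th left block, $\sum_i|A_i\cap[t]|\le q(j-1)/T\le t$.
- For $m\le t\le n-m$, summing (8) gives $\sum_i|A_i\cap[t]|\le qpt\le t$.
- For $jh\le n-t<(j+1)h$ with $0\le j<M$, the sets have in total at least $q(j-J)_+/T$ elements beyond $t$. Since $r\ge(J+2)h$ and $M\le q/T$, this number is at least $(j+1)h-r$. Hence $\sum_i|A_i\cap[t]|\le kq+r-(j+1)h\le t$.

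Lemma 6 gives a rainbow matching, a contradiction.

**Step 3: separation.** Put $\epsilon=q^{-1/3}$, and let $Q_i$ be the convex hull of the vectors $P_i(\mathbf x)$ over admissible $\mathbf x$. No point of $q^{-1}\sum_iQ_i$ has all coordinates at least $\epsilon$. Otherwise, choose the types independently according to the corresponding convex combinations. There are $O(T^2)$ coordinates, each bounded by $O(T^3)$, so Chebyshev's inequality yields a choice forbidden by Step 2.

By the minimax theorem, some nonzero nonnegative vector $\mathbf a$ has inner product at most $\epsilon\|\mathbf a\|_1$ with every point of $q^{-1}\sum_iQ_i$. Consequently there is an $i$ such that
$$\langle\mathbf a,P_i(\mathbf x)\rangle\le\epsilon\|\mathbf a\|_1\quad\text{for every $\mathbf x$ admissible for $i$}.\tag{11}$$
Fix this $i$. Denote the coordinates of $\mathbf a$, in order, by $\alpha_j,\beta_j,\alpha,\beta,\sigma$. Put
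$$w_l=\alpha+\sum_{j\ge l}\alpha_j\quad(l\ge2),\qquad v_l=\beta+\sum_{j\ge l}\beta_j\quad(l>J),\qquad v=v_{J+1}.$$
Both sequences are nonincreasing. Define
$$H(\mathbf x)=\sum_{l\ge2}w_l\Big(x_l-\frac1T\Big)-\sum_{l>J}v_l\Big(x'_l-\frac1T\Big),\qquad N(\mathbf x)=\sum_{l\le J}x_l'.$$
Rearranging (11) gives
$$\sigma u_i(\mathbf x)\le H(\mathbf x)-vN(\mathbf x)+\delta,\qquad\text{where }\delta=2T^{0.45}(\alpha+\beta)+\epsilon(w_2+v+\sigma).\tag{12}$$

Let $Z$ be a standard normal variable independent of $\mathbf X$, and put $Y=\sigma Z+H(\mathbf X)$ and $N=N(\mathbf X)$. These are independent, and $N$ is Poisson with mean $J/T$. The variable $Y$ is centered and infinitely divisible. Its Lévy measure $\Pi$ has mass $1/T$ for each nonzero $w_l$ and each nonzero $-v_l$.

Let $K$ be the measure $\min(|x|,x^2)\,\Pi(dx)$ together with an atom of mass $\sigma^2$ at $0$. Rescale $\mathbf a$ so that
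$$K(\mathbb R)+v=1.$$
Since $\alpha\le w_l$ and $\beta\le v_l$ for all $l$, we then have $\alpha,\beta=O(T^{-1/2})$. Also $w_2\le T$ and $v,\sigma\le1$. Hence $\delta\to0$.

For admissible $\mathbf x$, we have $\gamma(G_i(\mathbf x))\le\mathbb P(-Z\le u_i(\mathbf x))+1/T$. So (9) and (12) give
$$\mathbb P(A\in\mathcal F_i,\ \operatorname{type}(A)\in\mathcal Y)\le\mathbb P(Y-vN\ge-\delta,\ \mathbf X\in\mathcal Y)+o(1).\tag{13}$$

**Step 4: the limit.** Pass to a subsequence on which $v\to v_*$ and $K\to K_*$ weakly on the compact space $[-1,\infty]$. We have
$$\mathbb Ee^{\mathrm i\theta Y}=\exp\int\frac{e^{\mathrm i\theta x}-1-\mathrm i\theta x}{\min(|x|,x^2)}\,K(dx).$$
The integrand extends continuously, with values $-\theta^2/2$ at $0$ and $-\mathrm i\theta$ at $\infty$. So $Y$ converges in law to some $Y_*\in\mathcal I(v_*)$ with mean $-K_*(\{\infty\})\le0$. By the normalization, $v_*=0$ and $Y_*=0$ cannot both hold.

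Let $N_*$ be an independent Poisson variable of mean $\rho$. By (13) and the portmanteau theorem, $\mathbb P(Y_*\ge v_*N_*)\ge\psi(\rho)$.

Suppose $v_*>0$. Proposition 5(b) gives $Y_*=0$. Apply (13) with $\mathcal Y=\{\mathbf x:N(\mathbf x)\ge1\}$. It shows that the members of $\mathcal F_i$ meeting the last $Jh=r-o(q)$ vertices have density $o(1)$. A uniform $k$-set meets a given set of $o(q)$ vertices with probability $o(1)$. Hence $\mu(\mathcal F_i\setminus\mathcal K)\to0$.

Suppose $v_*=0$. Proposition 5(a) gives $Y_*=w(P-1)$, so $K_*$ is a single atom of mass $\min(w,w^2)$ at $w$. The indices $l$ with $w_l>w/2$ therefore form an initial interval of $\{2,\dots,M\}$ of length $(1+o(1))T$. The sum of all the other terms of $Y$ tends to $0$ in probability.

Let $\mathcal Y$ consist of the types with $x_l=0$ on this interval. When $\mathbf X\in\mathcal Y$, these indices contribute at most $-w/2+o(1)$ to $Y$. By (13), the members of $\mathcal F_i$ avoiding these blocks have density $o(1)$. The blocks lie within the first $(1+o(1))q$ vertices, so $\mu(\mathcal F_i\setminus\mathcal S)\to0$. ∎

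*Proof of Theorem 2.* Take a sequence of shifted counterexamples with $k,q\to\infty$. Restricting a shifted family to an initial segment $[n']$ does not decrease its density. To see this, map a random $n'$-subset of $[n]$ increasingly onto $[n']$. So we may assume $n=kq+\lceil\rho q\rceil$. Proposition 7 then gives $\mu(\mathcal F_i)\le\psi(\rho)+o(1)$ for some $i$ along a subsequence, a contradiction. ∎

*Proof of Corollary 3.* For each agent, the random bundle $X$ is unacceptable with probability less than $\tau$. This follows by considering a most valuable unacceptable bundle.

Let $n=(k+1)q$, regard the goods as elements of $[n]$, and let $\mathcal F_i$ consist of the $k$-sets whose goods form a bundle acceptable to $i$. As $k\to\infty$, the goods in a uniform $k$-set converge in law to $X$. So $\mu(\mathcal F_i)>1-\tau$ for large $k$. Theorem 2, with $\rho=1$ and $\varepsilon=1/e-\tau$, gives disjoint acceptable bundles when $q\ge q_0(\tau)$. Distribute the remaining goods arbitrarily.

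If $\tau\le1/q$, a uniformly random allocation succeeds with positive probability. Hence $\tau=\min\{1/3,1/q_0(1/3)\}$ works for every $q$. ∎

## 4. Matchings that use a sparse family

A counterexample to Theorem 1 could exceed the bound by a single edge. We therefore need a matching lemma with no lower bound on the smallest density.

**Lemma 8.** *Let $j,q\to\infty$ and $|V|=jq+\Theta(q)$, with the last term positive. Let $\mathcal G_1\subseteq\dots\subseteq\mathcal G_q\subseteq\binom Vj$ have densities $\beta_1,\dots,\beta_q$, with $\beta:=\beta_1>0$. Suppose that $2\le m=o(q)$ and $\beta_m\to1$. Put $D=\sum_{i=2}^m(1-\beta_i)$. Assume one of the following.*

*(a) $D\le0.7q\beta$.*

*(b) $D\le q\beta$, $\beta\to0$, and there is $\mathcal H\subseteq\binom V{j+1}$ of density at least $\beta/2$ such that every $j$-subset of a member of $\mathcal H$ lies in $\mathcal G_1$.*

*Then, far enough along the sequence, there is a rainbow matching.*

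*Proof.* We select $m-1$ sets one at a time and delete their vertices. The symbol $\mu$ denotes density on the current vertex set, whose size we call $N$.

**Selecting one set.** Let $u\in\{j,j+1\}$ and $\lambda=u/(N-u)=(1+o(1))/q$. Consider the operator that averages a function on $u$-sets over the $u$-sets disjoint from a given one. Its eigenvalues are those of the normalized Kneser graph. On the degree-$i$ component the eigenvalue is $(-1)^i\binom ui/\binom{N-u}i$, which has absolute value at most $\lambda^i$.

It follows that deleting a uniform $u$-set changes the density of a $u$-uniform family $\mathcal G$ by at most $\lambda^2\mu(\mathcal G)(1-\mu(\mathcal G))$ in mean square. The same holds if $\mathcal G$ is $(u-1)$-uniform: apply the operator to the proportion of $(u-1)$-subsets that lie in $\mathcal G$.

Let $\mathcal E$ be a nonempty $u$-uniform family. Let $f$ be the degree-one component of $\mathbf 1_{\mathcal E}$, and put $W=\mathbb Ef^2\le\mu(\mathcal E)$. The mean square change of $\mu(\mathcal E)$ is at most $\lambda^2W+\lambda^4\mu(\mathcal E)$.

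Conditioning the deleted set to lie in $\mathcal E$ multiplies these bounds by at most $1/\mu(\mathcal E)$. Since $1.1^{-2}+3\cdot5^{-2}<1$, Markov's inequality gives a member of $\mathcal E$ whose deletion changes
$$\mu(\mathcal E)\ \text{ by at most }\ 1.1\lambda\sqrt{W/\mu(\mathcal E)+\lambda^2},\tag{14}$$
and changes, for each of three prescribed $j$-uniform families $\mathcal G$,
$$\mu(\mathcal G)\ \text{ by at most }\ 5\lambda\sqrt{\mu(\mathcal G)(1-\mu(\mathcal G))/\mu(\mathcal E)}.\tag{15}$$

**First stage.** Let $a\ge1$ be least with $\beta_{a+1}\ge0.01$. Then $a<m$ and $a-1\le D/0.99$. We select $a$ members of $\mathcal E$, where $\mathcal E=\mathcal G_1$ in case (a) and $\mathcal E=\mathcal H$ in case (b). The prescribed families are $\mathcal G_1$, $\mathcal G_{a+1}$ and $\mathcal G_m$. We show by induction that $\mu(\mathcal E)\ge\beta/5$ before each selection.

In case (a), by (14), the loss in at most $a-1$ steps is at most $(1.1+o(1))(0.7/0.99)\beta<0.8\beta$.

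In case (b), by (15), each earlier step increases $\sqrt{\mu(\mathcal G_1)}$ by $O(1/(q\sqrt\beta))$. Since $a-1=O(q\beta)$, we keep $\mu(\mathcal G_1)=O(\beta)=o(1)$. Every vertex link of $\mathcal H$ is contained in $\mathcal G_1$. So, for a uniform $u$-set $A$, the probabilities $\delta_v=\mathbb P(A\in\mathcal H\mid v\in A)$ are uniformly $o(1)$, and so is their average $\mu(\mathcal H)$. Now
$$f(A)=\sum_{v\in A}c_v,\qquad c_v=\frac{N-1}{N-u}\big(\delta_v-\mu(\mathcal H)\big),\qquad W=(1+o(1))\frac uN\sum_vc_v^2.$$
The fourth moment of such a sum is at most its value under sampling with replacement [14, Theorem 4]. Thus
$$\mathbb Ef^4=O\big(W^2+W\max_vc_v^2\big)=o(W).$$
Hölder's inequality gives $W^4=(\mathbb E[f\mathbf 1_{\mathcal H}])^4\le\mu(\mathcal H)^3\,\mathbb Ef^4$, so $W=o(\mu(\mathcal H))$. By (14), each step loses only $o(1/q)$. The loss in at most $a-1$ steps is $o(\beta)$, which completes the induction.

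In both cases we obtain $a$ disjoint members of $\mathcal G_1$. Moreover, the densities of $\mathcal G_{a+1}$ and $\mathcal G_m$ change by $o(1)$:

- If $q\beta\ge1/2$, then $a=O(q\beta)$. By (15), the total change is $O(a/(q\sqrt\beta))=O(\sqrt{a/q})$.
- If $q\beta<1/2$, then $a=1$. Both families have $1-\mu\le D\le q\beta$, so by (15) the change is $O(q^{-1/2})$.

**Second stage.** Select $m-1-a$ members of $\mathcal G_{a+1}$, with $\mathcal G_m$ prescribed. The density of $\mathcal G_{a+1}$ starts at $0.01-o(1)$ or more. So each of these $o(q)$ steps changes both densities by $O(1/q)$.

**Third stage.** At least $j(q-m+1)+\Omega(q)$ vertices remain, and $\mathcal G_m$ has density $1-o(1)$ on them. Theorem 2 gives $q-m+1$ disjoint members of $\mathcal G_m$ there. Since the families are nested, the three stages together give a rainbow matching. ∎

## 5. Proof of Theorem 1

**Reduction.** Fix $s$. It suffices to prove the conjecture for all $k$ and $kq\le n\le kq+s$. Indeed, at $n=kq+s$ we have
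$$|\mathcal S|\ge s\binom{kq-1}{k-1}=|\mathcal K|.$$
For $n>kq+s$ and $k\ge2$, split a shifted family into the members avoiding $n$ and the link of $n$. Both have matching number at most $s$, because $q$ disjoint members of the link could be extended by $q$ distinct unused vertices. Induction on $n$ and Pascal's identity then give $|\mathcal F|\le|\mathcal S|$. The case $k=1$ is trivial.

Suppose the theorem is false. Then there is a sequence of shifted families with $q\to\infty$, $n=kq+r$, $0\le r\le s$, and
$$\nu(\mathcal F)<q,\qquad|\mathcal F|>\max\{|\mathcal S|,|\mathcal K|\}.$$
By Theorem A and [7], $k\to\infty$. Pass to a subsequence with $r/q\to\rho\in[0,1]$.

If $\rho=0$, then $\mu(\mathcal K)\to1$, so $\mu(\mathcal F\setminus\mathcal K)\to0$. If $\rho>0$, apply Proposition 7 with all families equal to $\mathcal F$. Along a subsequence, one of the following two cases holds.

In both cases we use a simple observation. If $\beta_2\le\dots\le\beta_h\le1$, $h=\Omega(q)$ and $\sum_{i=2}^h(1-\beta_i)=o(q)$, then $\beta_m\to1$ for some $2\le m=o(q)$. This holds because the sum is at least $(m-1)(1-\beta_m)$.

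**Case 1: $\mu(\mathcal F\setminus\mathcal K)\to0$.** Since $|\mathcal F|>|\mathcal S|$, we have $e^{-\rho}\ge1-1/e$. Hence $e^\rho-1<0.59$.

Let $h=\lceil q/100\rceil$ and $V=[kq-h]$, so that $|V|=(k-1)q+(q-h)$. For $i\le h$ define
$$\mathcal G_i=\Big\{B\in\tbinom V{k-1}:B\cup\{kq+1-i\}\in\mathcal F\Big\},$$
and put $\mathcal G_i=\mathcal G_h$ for $h<i\le q$. These families are nested. Let $\beta_i$ be their densities, and put $\beta=\beta_1$.

Let $E\in\mathcal F\setminus\mathcal K$. By shiftedness, every $(k-1)$-subset of $V$ containing $E\cap V$ lies in $\mathcal G_1$. So, for each fixed value of $E\setminus V$, at most a proportion $\beta$ of the possible sets $E\cap V$ occur. Therefore
$$|\mathcal F\setminus\mathcal K|\le\beta\Big(\binom nk-|\mathcal K|\Big)\le0.6\,\beta|\mathcal K|.$$
In particular $\beta>0$. On the other hand,
$$|\mathcal K\setminus\mathcal F|\ge\binom{|V|}{k-1}\sum_{i=2}^h(1-\beta_i)=\big(e^{-0.01}+o(1)\big)\frac{|\mathcal K|}q\sum_{i=2}^h(1-\beta_i).$$
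Since $|\mathcal K\setminus\mathcal F|<|\mathcal F\setminus\mathcal K|$, the last sum is both $o(q)$ and at most $0.7q\beta$.

Lemma 8(a) gives disjoint sets $B_i\in\mathcal G_i$. For $i\le h$, add the vertex $kq+1-i$ to $B_i$. To each of the other $q-h$ sets, add a different one of the $q-h$ unused vertices of $V$. By shiftedness, we obtain $q$ disjoint members of $\mathcal F$, a contradiction.

**Case 2: $\rho>0$ and $\mu(\mathcal F\setminus\mathcal S)\to0$.** We use Frankl's decomposition [8]. Let $V=[n]\setminus[q]$, so that $|V|=(k-1)q+r\le kq-1$. Define
$$\mathcal G_i=\Big\{B\in\tbinom V{k-1}:B\cup\{q+1-i\}\in\mathcal F\Big\}\quad(1\le i\le q),\qquad\mathcal H=\mathcal F\cap\tbinom Vk.$$
The $\mathcal G_i$ are nested and have no rainbow matching. Let $\beta_i$ be their densities, put $\beta=\beta_1$, and let $\eta$ be the density of $\mathcal H$ in $\binom Vk$.

By shiftedness, all $(k-1)$-subsets of members of $\mathcal H$ lie in $\mathcal G_1$, so $\eta\le\beta$. Also $\eta\to0$, since $\mathcal H\subseteq\mathcal F\setminus\mathcal S$. Using $\binom{|V|}k\le s\binom{|V|}{k-1}$, we obtain
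$$\binom{|V|}{k-1}\sum_{i=2}^q(1-\beta_i)\le|\mathcal S\setminus\mathcal F|<|\mathcal F\setminus\mathcal S|=|\mathcal G_1|+|\mathcal H|\le(\beta+s\eta)\binom{|V|}{k-1}.$$
Thus $\beta>0$, and
$$\sum_{i=2}^q(1-\beta_i)<\beta+s\eta=o(q).$$

Pass to a subsequence on which either $\eta\le\beta/2$ throughout or $\eta>\beta/2$ throughout. In the first situation $\beta+s\eta\le0.7q\beta$, so Lemma 8(a) applies. In the second, $\beta\to0$ and $\beta+s\eta\le q\beta$, so Lemma 8(b) applies. Either way the $\mathcal G_i$ have a rainbow matching, a contradiction. ∎
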